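# Superpolynomial growth of the homotopy groups of a sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the ranks of the homotopy groups of a fixed sphere of dimension at least 2 grow faster than every polynomial. The same holds for each simply connected finite complex with nontrivial rational homology.

## Introduction

How many essential maps are there between spheres? By Serre's theorem the groups $\pi_i(S^N)$ are finite with at most two exceptions, so one can ask how their size depends on $i$. Most of what is known concerns upper bounds. In the stable range the $\mathrm E_2$-term of the Adams spectral sequence is such a bound. Baues and Jibladze [BJ] improved it by computing the $\mathrm E_3$-term from the algebra of secondary cohomology operations. For a fixed sphere, Burklund and Senger [Bu, Appendix A] bounded the rank of $\pi_n(S^N)$ by $\exp(O(\log^3 n))$, improving the exponential bounds of Henn and Boyde.

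Lower bounds cannot be read off from a page of a spectral sequence, since the later differentials are unknown. The groups $\pi_i(S^2)$ are nonzero for all $i\ge2$, see [IMW]. Burklund [Bu] conjectured that his upper bound has the right order for the stable stems, and related this to conjectures of Mahowald, Ravenel and Shick. Unboundedness of the stable ranks is announced in [BHLS]. For a fixed sphere we know of no earlier lower bound which grows like a positive power of the degree.

We write $\operatorname{rank}G$ for the minimal number of generators of $G$.

**Theorem A.** *Let $N\ge2$ and let $C$ be any constant. For all sufficiently large $n$,*
$$\max_{i\le n}\ \operatorname{rank}\pi_i(S^N)\ \ge\ n^C .$$
*The same holds with $S^N$ replaced by any simply connected finite complex with nonzero reduced rational homology.*

This applies to the 2-sphere, and to all simply connected closed manifolds of positive dimension. It follows from a statement about large primes.

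**Theorem B.** *Let $q\ge3$ be odd and let $k\ge4$. For all sufficiently large primes $p$ there is an $i\le p^{2k}$ with*
$$\operatorname{rank}\pi_i(S^q)_{(p)}\ \ge\ p^{\,k^3/12-4k^2}.$$

The exponent is cubic in $k$, as is the exponent in the upper bound. The prime in Theorem A grows with $n$, however. We do not prove superpolynomial growth at a fixed prime, nor a lower bound in each single degree.

In the first part of the paper (chapters 1, 2, 3) we study the Thom spectrum $y=y(k)$ of [MRS]. Below degree $p^{2k}$ it has few cells, but its homotopy groups contain a very large piece of a polynomial ring. We show that a power of its periodicity class $v$ lives on a skeleton of comparatively small dimension. Hence this power acts on *unstable* homotopy groups with coefficients in skeleta of $y$.

In the second part (chapters 4, 5) we invert this power. The result is a nonzero homology theory on $y$-modules, which is assembled from $k+1$ layers of the Goodwillie tower of $S^q$. If $S^q$ had small homotopy groups, this theory would be annihilated by an ideal of height greater than $k$. That is impossible for a theory with $k+1$ layers.

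Several ideas are taken from earlier work.

- Mahowald, Ravenel and Shick [MRS] used the Snaith splitting of a triple loop space to produce elements of $\pi_*y$. Section 1.2 is a form of their argument.
- The comparison of cells and homotopy groups follows [Bu].
- The finite complex in chapter 3 is a variant of those of Mitchell [Mi] and Arone [Ar].
- Chapter 4 is modelled on the telescopic functors of Bousfield and Kuhn [Bo, Ku].
- The last step adapts the proof by ghost maps of the New Intersection Theorem for differential modules [ABIM].

## Chapter 1. The ring spectrum $y$ and its modules

In this chapter we compute the homotopy ring of $y$ in a range. We also show how to realize certain graded modules by $y$-modules.

### 1.1. The Thom spectrum

We fix $k\ge4$ and an odd $q\ge3$. All objects depend on a prime $p$ and are $p$-local. Assertions are made for all sufficiently large $p$, and the constants in $O(\cdot)$ are independent of $p$. We put
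$$m=p^k,\qquad d=2m-2,\qquad \lambda=m^2/p,\qquad \Lambda=\lambda\sqrt p .$$
Thus $\Lambda/\lambda\to\infty$ and $\Lambda/m^2\to0$.

Let $H=H\mathbb F_p$, let $\mathcal A$ be the Steenrod algebra and let $Q=Q_k$ be the Milnor operation of degree $d+1$. Let $K$ be Morava $K$-theory of height $k$ and $\kappa$ its connective cover, with a fixed $E_1$-structure [An]. We write $X^w$ for the $w$-skeleton of $X$. Unless stated otherwise CW structures are minimal, so that the cells form a basis of mod $p$ homology.

Let $J=J_{m-1}(S^2)$ be the James filtration. There is a fibre sequence
$$J\to\Omega S^3\to\Omega S^{2m+1}.$$
By Hopkins' theorem $H$ is the Thom spectrum of the double loop map $\Omega^2S^3\to BGL_1(S_{(p)})$ given by $1-p$. The $E_1$-ring $y$ is the Thom spectrum of its restriction to $\Omega J$. The map $y\to H$ is injective in homology and
$$H_*y\cong\mathbb F_p[\xi_1,\dots,\xi_k]\otimes E(\tau_0,\dots,\tau_{k-1}),$$
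see [MRS]. In particular $y\to H$ is an isomorphism on $\pi_i$ for $i<d$, and $y^\Lambda$ has at most $p^{2k^2}$ cells.

**(1.1.1) Lemma.** *There is a map of $E_1$-rings $y\to\kappa$ which is an isomorphism on $\pi_i$ for $i\le pd$.*

*Proof.* The Thom spectrum of the loop space preserves colimits, as a functor to $E_1$-rings, see [AB]. Since $J$ has dimension $2m-2$, the ring $y$ is built from $E_1$-cells of dimension at most $2m-3$. The fibre of $\kappa\to H$ is $(d-1)$-connected, so $y\to H$ lifts to $\kappa$. The lift is injective in homology. It is bijective below degree $2pm-2$ by comparison of dimensions. ∎

Let $W=\Sigma^\infty_+\Omega^3S^{2m+1}$. The holonomy $\Omega^2S^{2m+1}\times J\to J$ is a pointed map over $\Omega S^3$. Looping it and taking Thom spectra gives a map of $E_1$-rings
$$\mu:W\wedge y\to y$$
which is the identity on $y$. The homotopy orbit space of $\Omega^3S^{2m+1}$ acting on $\Omega J$ is $\Omega^2S^3$. Therefore
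$$y\wedge_WS\simeq H,\tag{1.1.2}$$
and the canonical map $y\to y\wedge_WS$ is the map $y\to H$ above.

### 1.2. The homotopy ring of $y$

By May's theorem $W$ is the free $E_3$-ring on $S^d$. It is thus graded by *weight*, $W=\bigvee_{w\ge0}W_w$, and $W_w$ is $(dw-1)$-connected.

By F. Cohen's computation [CLM] the ring $R=H_*W$ is free graded commutative. Its weight $w$ part lies in degrees $dw,\dots,dw+2w$, and is one-dimensional in degree $dw$. Among the polynomial generators of $R$ there are classes
$$b_{i,j},\qquad i>k,\ j\ge0,\qquad |b_{i,j}|=2p^{j+1}(p^i-1)-2 .$$

**(1.2.1) Proposition.** *Let $n<d(m-1)$ and $w=\lfloor n/d\rfloor$. The maps*
$$R_n=H_n(W_w)\longleftarrow\pi_n(y\wedge W_w)\xrightarrow{\ \mu\ }\pi_ny$$
*are isomorphisms. They identify $\pi_*y$ with $R$ multiplicatively in this range.*

*Proof.* The left map is bijective since the fibre of $y\to H$ is $(d-1)$-connected.

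Filter $y$ by $y\wedge_WW_{\ge w'}$. This stage is $(dw'-1)$-connected. By (1.1.2) its quotient by the next stage is $H\wedge W_{w'}$. The quotients with $w'<w$ have homotopy only in degrees below $dw$, and the stage $w+1$ is $n$-connected. Hence
$$\pi_ny\cong\pi_n(y\wedge_WW_{\ge w})\cong H_n(W_w).$$
The composite $y\wedge W_w\to y\wedge_WW_{\ge w}\to H\wedge W_w$ is induced by $y\to H$, so the right map is bijective. Both maps are restrictions of ring maps. ∎

Let $v\in\pi_dW$ be the bottom class. Its image in $\pi_dy$ maps to a generator of $\pi_*\kappa=\mathbb F_p[v]$.

Restriction along $\mu$ makes $v$ a natural endomorphism of every right $y$-module. On $Z\wedge y$ this endomorphism is left multiplication by $v$. Hence, for a left $y$-module $M$, any splitting or cofibre sequence of right modules involving $Z\wedge y$ gives one for $Z\wedge M=(Z\wedge y)\wedge_yM$ which commutes with $v$.

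**(1.2.2) Lemma.** *Let $Z$ be a finite spectrum with cells in an interval of length $O(d)$. Then the right $y$-module $Z\wedge y$ is a wedge of suspensions of $y$ and of modules $y/v^a$ with $a=O(1)$.*

*Proof.* The $\mathbb F_p[v]$-module $\kappa_*Z$ is a sum of cyclic modules. So $Z\wedge\kappa$ is a wedge of suspensions of $\kappa$ and of $\kappa/v^a$, with cells in the given interval. Let $Z'$ be the corresponding wedge of $y$-modules. By (1.1.1) the map $Z'\to Z\wedge\kappa$ lifts to $Z\wedge y$. The lift becomes an equivalence after applying $-\wedge_yH$, hence is an equivalence. ∎

### 1.3. Realization of modules

We consider the weight graded ring spectra $C=y\wedge W$ and $B=H\wedge W$. The latter is an $E_3$-ring with $\pi_*B=R$. A finite cell module over either ring is *narrow* if all its cells have weight $w$ and dimension $dw+e$ with $w,e=O(m/p)$.

**(1.3.1) Proposition.** *There is a functor $N\mapsto|N|$ from the homotopy category of narrow left $B$-modules to that of left $y$-modules with the following properties.*

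(a) *It preserves finite sums and cofibre sequences.*

(b) *$|B|=y$, and right multiplication by an element of $R$ of weight $O(m/p)$ is carried to right multiplication by the corresponding element of $\pi_*y$.*

(c) *There is a natural isomorphism $\pi_n|N|\cong\pi_nN$ for $n\le\Lambda$.*

*Proof.* Let $M$ be a narrow $C$-module. In weight $w$ the fibre of $M\to B\wedge_CM$ is $(dw+d-O(m/p))$-connected. So base change from $C$ to $B$ is fully faithful on the homotopy category of narrow modules. Lifting attaching maps one at a time shows that it is an equivalence. For $N=B\wedge_CM$ we put $|N|=y\wedge_CM$, using $\mu$. This gives (a) and (b).

For (c) let $w$ be the integer with $-m<n-dw<m-1$, and put $\Theta_n(M)=\pi_n(M_w)$. The connectivity estimate gives $\Theta_n(M)=\pi_n(N_w)$.

In degrees at most $\Lambda+1$, the homotopy of $N_{w'}$ lies within $o(m)$ of $dw'$. Hence $\Theta_n(M)=\pi_nN$ in these degrees, and $\Theta_*$ carries cofibre sequences to long exact sequences. The natural map $\Theta_n(M)\to\pi_n|N|$ is bijective for a single cell by (1.2.1). The five lemma proves (c). ∎

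## Chapter 2. The layers of the Goodwillie tower

In this chapter we show that the $y$-homology of each layer is generated by a free module up to powers of $v$. We then show that the tower as a whole is not acyclic at height $k$.

### 2.1. The tower of an odd sphere

Let $\Delta_j=(\mathbb Z/p)^j$. Its reduced real regular representation $\rho_j$ is a representation of $\Delta_j\rtimes GL_j(\mathbb F_p)$. Let $e_j$ be the Steinberg idempotent. For odd $r\ge1$ put
$$L_{j,r}=e_j\,(S^{r\rho_j})_{h\Delta_j}.$$
Let $P_j(S^r)$ be the $p^j$-th Goodwillie approximation of the identity functor at $S^r$. Let $\Phi$ be the Bousfield–Kuhn functor of height $k$. It preserves fibre sequences, and $\Phi\Omega^\infty$ is telescopic localization [Bo, Ku].

We use the following results of Arone–Mahowald [AM], Arone–Dwyer [AD] and Mitchell–Priddy [MP].

**(G1)** There are fibre sequences $\Omega^\infty\Sigma^{r-j}L_{j,r}\to P_j(S^r)\to P_{j-1}(S^r)$, with $P_{-1}=*$. Double suspension induces on the layers the maps given by $S^{r\rho_j}\subset S^{(r+2)\rho_j}$. For $r\ge3$ the map $S^r\to P_j(S^r)$ is at least $p^j$-connected.

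**(G2)** $H^*L_{j,r}$ is free over the subalgebra $\mathcal A(j-1)$ generated by $\beta,P^1,\dots,P^{p^{j-2}}$.

**(G3)** $\Phi(S^r)\to\Phi P_k(S^r)$ is an equivalence. In particular $\Phi P_k(S^1)=0$.

**(G4)** The bottom cell of $L_{k,1}$ has dimension $2m-2-k$.

We abbreviate $P_j=P_j(S^q)$ and $D_j=\Sigma^{q-j}L_{j,q}$.

As a representation of $\Delta_j$, $r\rho_j$ is a sum of complex characters. So its Thom class $U$ is annihilated by all Milnor operations. The $Q$-homology of $H^*(B\Delta_j)\cdot U$ is
$$\mathbb F_p[t_1,\dots,t_j]/(t_1^m,\dots,t_j^m)\cdot U,\qquad |t_i|=2 .\tag{2.1.1}$$
Hence for $j\le k$ the $Q$-homology of $L_{j,r}$ is even and lies in degrees $O(d)$. For $j>k$ it vanishes by (G2).

### 2.2. The $y$-homology of the layers

**(2.2.1) Definition.** A *bounded module* is a left $y$-module of finite type, given for each $p$, which has no homotopy below degree $-O(\lambda)$.

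**(2.2.2) Lemma.** *Let $X$ be a connective spectrum of finite type whose $Q$-homology vanishes above degree $w_0$. Let $M$ be a bounded module and $n=O(\lambda)$. There is an $a=O(\lambda/d)$ such that $v^a\pi_n(X\wedge M)$ lies in the image of $\pi_*(X^{w_0+d}\wedge M)$. If the $Q$-homology is zero, then $v^a\pi_n(X\wedge M)=0$.*

*Proof.* Put $h=d/2$. If a subquotient of $X$ has cells in at most $d+1$ consecutive dimensions, then its smash product with $y$ is free. Indeed $\pi_iy=0$ for $0<i<d$, and the cellular differential vanishes mod $p$.

Suppose we attach the next $h$ dimensions to such a subquotient. The attaching map is a matrix with entries in $\pi_iy$, $i<2d$. By (1.1.1) it is $v$ times the dual of $Q$, up to a unit, since $Q$ is the first $k$-invariant of $\kappa$.

Now let $x\in\pi_*(X^t\wedge M)$ with $t-h\ge w_0$. Its image in $(X^t/X^{t-h})\wedge M$ is an element $z\in H_*X\otimes\pi_*M$. This element lifts to $(X^t/X^{t-h-d-1})\wedge M$, so $Q(vz)=0$. By hypothesis $vz=Qz'$ for some $z'$.

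In $(X^{t+d+1}/X^{t-h})\wedge M$ the boundary of $z'$ is $v^2z$, up to a unit. Hence the image of $v^2x$ in $\pi_*(X\wedge M)$ comes from $X^{t-h}\wedge M$.

We can start with $t=O(\lambda)$, and $O(\lambda/d)$ such steps prove the first assertion. If the $Q$-homology is zero we continue until $t<0$. ∎

**(2.2.3) Corollary.** *For $j\le k$ there are a finite wedge $G_j$ of spheres of dimensions $O(d)$ and a map of right modules $G_j\wedge y\to D_j\wedge y$ with the following property. For $M$ bounded and $n=O(\lambda)$, the image of $\pi_*(G_j\wedge M)$ contains $v^a\pi_n(D_j\wedge M)$ for some $a=O(\lambda/d)$. For $j>k$ this holds with $G_j=*$.*

*Proof.* Apply (1.2.2) to the skeleton in (2.2.2), and let $G_j\wedge y$ be the free part. The homotopy groups of $(y/v^c)\wedge_yM$ are annihilated by $v^{2c}$. ∎

### 2.3. The Morava $K$-theory of the tower

The Morava $E$-theory of the layers is studied in [BR]. We need the following consequence, for which we give a proof.

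**(2.3.1) Proposition.** *$K_*\Phi P_k\ne0$.*

*Proof.* Let $E$ be Morava $E$-theory of height $k$ and let $j\le k$. The module $M_j=E^0L_{j,1}$ is finitely generated free, and $E^1L_{j,1}=0$. We first show that
$$\operatorname{rank}M_j=p^{\binom j2}\binom kj_p,\tag{2.3.2}$$
where $\binom kj_p$ is the Gaussian binomial coefficient.

This rank is the multiplicity of the Steinberg module $St$ in (2.1.1). The group $GL_j$ acts on $U$ by the Legendre symbol $\varepsilon$ of the determinant. The truncated polynomial ring has Brauer character $g\mapsto m^{\dim\ker(g-1)}$. This is also the character of the permutation module on $\operatorname{Hom}(\Delta_j^\vee,\mathbb F_p^k)$.

The injective homomorphisms form $\binom kj_p$ free orbits, and each contributes $\dim St=p^{\binom j2}$. The stabilizer of a homomorphism with kernel $N\neq0$ contains $GL(N)$ and the unipotent radical of the parabolic subgroup of $N$. The invariants of $St$ under this radical are a sum of Steinberg modules of $GL(N)$. They do not contain $\varepsilon$, so these orbits contribute nothing. This proves (2.3.2).

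Put $n=(q-1)/2$. We use the invariant Thom class of $\rho_j\otimes\mathbb C$ to identify $E^0L_{j,q}$ with $M_j$. Then $L_{j,1}\to L_{j,q}$ induces multiplication by $c_j^n$, where $c_j$ is the Euler class of $\rho_j\otimes\mathbb C$.

Let $\mathcal O$ be the discrete valuation ring $(E^0)_{(p)}$. Extend its valuation to an algebraic closure of its fraction field. The $p$-torsion points of the formal group there form a group $\Gamma\cong\mathbb F_p^k$. The algebra $E^0B\Delta_j$ becomes the algebra of functions on $\operatorname{Hom}(\Delta_j^\vee,\Gamma)$.

By (2.3.2), $M_j$ becomes a sum of spaces of dimension $p^{\binom j2}$, one for each $j$-dimensional subspace $\Gamma'\subset\Gamma$. On such a summand $c_j$ acts as the product of the coordinates of the nonzero points of $\Gamma'$.

Since $v_1$ is a unit in $\mathcal O$, exactly $p-1$ nonzero points have a coordinate of positive valuation. They form a line, and the product of their coordinates has valuation 1. Therefore $c_j$ is injective on $M_j\otimes\mathcal O$, with cokernel of length $p^{\binom j2}\binom{k-1}{j-1}_p$. For $j=0$ the length is 0.

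Let $Z$ be the cofibre of $\Phi P_k(S^1)\to\Sigma^{1-q}\Phi P_k(S^q)$. By (G1), $E^*Z\otimes\mathcal O$ has finite length in each degree. The difference of the lengths in even and odd degree is, up to sign,
$$n\sum_{j=1}^k(-1)^jp^{\binom j2}\binom{k-1}{j-1}_p=-n\prod_{a=1}^{k-1}(1-p^a)\ne0 .$$
So $E^*Z\ne0$. By (G3), $E^*\Phi P_k\neq0$, and hence $K_*\Phi P_k\ne0$. ∎

## Chapter 3. Compression of a power of $v$

In this chapter we find a power of $v$ whose degree is much larger than the dimension of a skeleton carrying it. For this we need a finite complex of type $k$ and of dimension $O(\lambda)$.

### 3.1. A finite complex with free cohomology

We write $\Delta=\Delta_k$, $\rho=\rho_k$ and $L=L_{k,1}$. Let $T_i$ be the Stiefel manifold of orthonormal $i$-frames in $\rho\otimes\mathbb C=\mathbb C^{m-1}$. Put $T=T_{m/p}$ and
$$F=e_k\,(T_+\wedge S^\rho)_{h\Delta}.$$

A nontrivial element of $\Delta$ fixes a subspace of dimension $m/p-1$, so $\Delta$ acts freely on $T$. Thus $F$ is a finite connective spectrum of dimension $O(\lambda)$. Since $T$ is $2(m-1-m/p)$-connected, the map $\iota:F\to L$ is a homology isomorphism in degrees up to $3m-O(m/p)$.

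**(3.1.1) Lemma.** *$H^*F$ is free over $\mathcal A(k-1)$.*

*Proof.* The map $T_{i+1}\to T_i$ is the sphere bundle of a bundle which is equivariantly stably $\rho\otimes\mathbb C-\mathbb C^i$. Its Euler class is the Chern class $c_{m-1-i}(\rho\otimes\mathbb C)$.

These Chern classes are zero except for the Dickson invariants, which form a regular sequence in $H^*B\Delta$. By induction, $H^*_\Delta(T_i)$ is free over the quotient of $H^*B\Delta$ by the Dickson invariants which have occurred so far. So each Euler class acts either as zero or injectively, and the Gysin sequences are short exact.

Put $M_{i,r}=H^*e_k(T_{i+}\wedge S^{r\rho})_{h\Delta}$ for odd $r$. We obtain short exact sequences of $\mathcal A$-modules whose terms are $M_{i,r}$, $M_{i+1,r}$ and a suspension of $M_{i,r+2}$. Over the finite Hopf algebra $\mathcal A(k-1)$, if two terms are free then so is the third. The modules $M_{0,r}$ are free by (G2), and induction on $i$ finishes the proof. ∎

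**(3.1.2) Lemma.** *There is a class $\alpha\in\pi_{n_0}(F\wedge y)$, with $n_0=O(m)$, whose image in $K_*L$ is nonzero. In particular $F$ has type $k$.*

*Proof.* Let $x$ be a nonzero bottom class of $H^*L$. By (G2) the class $Q_0\cdots Q_{k-1}x$ is nonzero. By (G4) its degree is $n_0=2m+O(m/p)$.

Each $Q_i$ removes one exterior factor in $H^*B\Delta$, so this class is $U$ times a polynomial in the $t_i$. The polynomial has degree less than $m$. By (2.1.1) the $Q$-homology of $L$ is nonzero in degree $n_0$.

The $Q$-homology is even, so the Atiyah–Hirzebruch spectral sequence for $K_*L$ has no differentials after the one given by $Q$. Finally, $n_0$ is less than $d$ above the bottom cell. Therefore
$$\pi_{n_0}(F\wedge y)=H_{n_0}F=H_{n_0}L=\pi_{n_0}(L\wedge y),$$
and we can take for $\alpha$ any class which is nonzero in $Q$-homology. The last assertion follows with (3.1.1). ∎

**(3.1.3) Lemma.** *Let $\delta=2(p-1)p^{k-1}$, and let $Z$ be a spectrum of finite type with cells only in dimensions above $w$. An element of $\pi_n(F\wedge Z)$ of Adams filtration at least $b$ is zero if $n\le w+b(\delta-1)$.*

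*Proof.* If an $\mathcal A$-module $M$ is free over $\mathcal A(k-1)$, then $\mathcal A\otimes_{\mathcal A(k-1)}M$ is free over $\mathcal A$. The kernel of its projection to $M$ is the tensor product of $M$ with the positive degree part of $\mathcal A/\!/\mathcal A(k-1)$. This kernel is again free over $\mathcal A(k-1)$, and it begins at least $\delta$ degrees higher than $M$.

Iterating, we get $\operatorname{Ext}^{s,t}_{\mathcal A}(H^*(F\wedge Z),\mathbb F_p)=0$ for $t\le w+s\delta$. The Adams spectral sequence gives the result. ∎

### 3.2. The compression

**(3.2.1) Theorem.** *There are integers $\ell\ge\lambda$ and $a_0$ such that $d_0=a_0d$ satisfies $20\ell\le d_0=O(\lambda)$, and such that $v^{a_0}$ is represented by a map*
$$u:S^{d_0}\to y^\ell .$$

*Proof.* We first construct a map of right $y$-modules $\varphi:F\wedge y\to\Sigma^sy$ with $\varphi(\alpha)=v^{a'}$ and $a'=O(\lambda/d)$.

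Let $DF$ be the Spanier–Whitehead dual of $F$. Apply (2.2.2) to the class of $\iota$ in $\pi_0(L\wedge DF\wedge y)$. It shows that $v^a\iota$ factors through a map of right modules
$$\psi:\Sigma^{ad}F\wedge y\to L^{w}\wedge y,\qquad w=O(d),\quad a=O(\lambda/d).$$
By (3.1.2) the class $\psi(\alpha)$ is nonzero in $K_*L^w$. So by (1.2.2) its component in some free summand of $L^w\wedge y$ has nonzero image in $K_*$. This component has degree $a'd=O(\lambda)$ for some $a'$, and by (1.2.1) it is a unit multiple of $v^{a'}$. Projection to this summand gives $\varphi$, with $s=O(\lambda)$.

The class $v$ is zero in $H_*y$, since $H_*y$ embeds in $H_*H$. So $v^b\alpha$ has Adams filtration at least $b$. By (3.1.3) it vanishes in $F\wedge(y/y^{w'})$ for
$$w'=n_0+b(d-\delta+1)\le n_0+2bm/p .$$
Hence $v^{a'+b}=\varphi(v^b\alpha)$ factors through $\Sigma^{-s}F\wedge y^{w'}$. The dimension of this spectrum is at most $c\lambda+2bm/p$, with a constant $c$ independent of $b$.

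Take $\ell=\lceil c+1\rceil\lambda$ and $b=\lceil20\ell/d\rceil$. Then $2bm/p=O(\lambda/p)$, so the dimension is at most $\ell$. Cellular approximation gives $u$, with $a_0=a'+b$. ∎

## Chapter 4. Unstable homotopy groups with coefficients in $y$-modules

In this chapter we use $u$ to localize the homotopy groups of a space. The number of applications of $u$ is kept bounded as $p$ varies. In this way we never leave the range in which $\pi_*y$ is known.

### 4.1. The groups $U$

Fix an infinite set of primes. Let $\mathbf S$ be the abelian category of sequences of abelian groups indexed by these primes, modulo sequences which are almost always zero. We work in the abelian category $\operatorname{Ind}\mathbf S$ of ind-objects.

A system $(G_t)_{t\ge t_0}$ is zero in $\operatorname{Ind}\mathbf S$ exactly if for each $t$ there is a $t'$, independent of $p$, such that $G_t\to G_{t'}$ vanishes for almost all $p$. Levelwise exact sequences are exact.

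Let $Z$ be a finite spectrum with cells in dimensions $[-w,w]$, and let $n\ge4w+10$. By Freudenthal's theorem $\Sigma^nDZ$ is the suspension spectrum of a unique highly connected finite complex $Z[n]$, which is a double suspension. For a pointed space $Y$ we put
$$\pi_n(Y;Z)=[Z[n],Y].$$

A stable map $\Sigma^eZ\to Z'$ induces a homomorphism $\pi_n(Y;Z)\to\pi_{n+e}(Y;Z')$ whenever its dual lies in the Freudenthal range. This homomorphism depends additively on the map. In that range, cofibre sequences in $Z$ give long exact sequences, and so do fibre sequences in $Y$. All maps used below lie in that range once $t$ exceeds a bound independent of $p$.

Let $M$ be a bounded module. A cellular approximation of the action of $y$, together with $u$, gives maps
$$\Sigma^{d_0}M^w\to y^\ell\wedge M^w\to M^{w+\ell}.$$
They are unique up to homotopy in $M^{w+\ell+1}$.

**(4.1.1) Definition.** For a sequence of integers $i=O(\lambda)$ we define ind-objects
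$$U_i(Y;M)=\bigl(\pi_{i+td_0}(Y;M^{2t\ell})\bigr)_t,\qquad V_i(M)=\bigl(\pi_{i+td_0}M\bigr)_t .$$
The transition maps are induced by $u$ and by $v^{a_0}$ respectively. The inequality $d_0\ge20\ell$ ensures that the first system is defined for large $t$.

**(4.1.2) Lemma.**

(a) *$U_*(Y;M)$ is a functor of $Y$ and $M$. It carries fibre sequences in $Y$ and cofibre sequences in $M$ to long exact sequences.*

(b) *For a connective spectrum $X$ of finite type, $U_*(\Omega^\infty X;M)\cong V_*(X\wedge M)$ naturally.*

*Proof.* Each transition raises the allowed skeleton by $2\ell$, whereas $u$ uses only $\ell+1$ dimensions, including those needed for homotopies. So any error of $O(\lambda)$ in the skeleta is absorbed after a bounded number of transitions.

By cellular approximation, $U$ is therefore a functor which commutes with suspension and is independent of CW structures, minimal or not. For a cofibre sequence we choose a CW pair and approximate the action as a map of pairs. The skeleta then form cofibre sequences compatible with $u$. This proves (a).

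For (b) we have $\pi_n(\Omega^\infty X;Z)=\pi_n(X\wedge Z)$, and the inclusions of skeleta give a map $U\to V$. For $n=i+td_0$ we have $\pi_n(X\wedge M)=\pi_n(X\wedge M^{n+1})$. Applying $u$ a further $s$ times takes this group to the skeleton of dimension $n+1+s(\ell+1)$. This dimension is at most $2(t+s)\ell$ for some $s$ independent of $p$. These maps give the inverse. ∎

From now on we write $U(M)=U_*(S^q;M)$. By (G1), $U(M)=U_*(P_{2k};M)$. The layers with $j>k$ contribute nothing, by (2.2.3) and (4.1.2). Hence
$$U(M)\cong U_*(P_k;M).\tag{4.1.3}$$

### 4.2. Ghost maps

**(4.2.1) Definition.** A map of bounded modules is a *ghost* if, for each constant $c$ and almost all $p$, it is zero on $\pi_n$ for all $n\le c\lambda$.

**(4.2.2) Proposition.** *A composite of $k+1$ ghosts induces zero on $U$.*

*Proof.* By (2.2.3) the natural map $V_*(G_j\wedge M)\to V_*(D_j\wedge M)$ is an epimorphism. Since $G_j$ is a wedge of spheres, a ghost induces zero on its source, and hence on its target. The exact sequences
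$$V_*(D_j\wedge M)\to U_*(P_j;M)\to U_*(P_{j-1};M)$$
show by induction that a composite of $j+1$ ghosts is zero on $U_*(P_j;-)$. Now use (4.1.3). ∎

We call a bounded module *free* if it is $G\wedge y$ for a wedge of spheres $G$.

**(4.2.3) Proposition.** *There is a free bounded module on which $U$ is nonzero.*

*Proof.* We first show that $U(F\wedge\kappa)\ne0$. In the definition of this object we may use the subcomplexes $F\wedge\kappa^{2t\ell}$ in place of skeleta.

For each $p$ choose a $v_k$-self map $\omega$ of $F$, see [HS]. It is realized on $F[n]$ for large $n$, and its smash products with the complexes $Z[n']$ commute with maps of $Z$. By the construction of $\Phi$ in [Bo, Ku] we have, naturally in $Y$ and $Z$,
$$\operatorname{colim}_s\pi_{n+s|\omega|}(Y;F\wedge Z)=\pi_n(\Phi Y\wedge F\wedge Z).$$

For a fixed $p$ the system $\pi_{i+td_0}(Y;F\wedge\kappa^{2t\ell})$ is defined for all large $t$. Once $t$ exceeds a bound depending on $p$, the self map acts on it. So the system maps compatibly to $K_i(\Phi Y\wedge F)$. We obtain a morphism to a constant ind-object,
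$$\theta:U_i(Y;F\wedge\kappa)\to K_i(\Phi Y\wedge F),$$
which is natural in $Y$ and compatible with fibre sequences.

For $Y=\Omega^\infty D_j$ the map $\theta$ is induced by $\kappa_*(D_j\wedge F)\to K_*(D_j\wedge F)$. The source is a sum of cyclic $\mathbb F_p[v]$-modules. A free summand generated in degree $e$ contributes to the $Q$-homology of $D_j\wedge F$ in degree $e$. A summand $\mathbb F_p[v]/v^a$ with $a\ge2$ contributes in degree $e+ad+1$.

This $Q$-homology lies in degrees $O(\lambda)$, by (2.1.1) and the Künneth formula. So the free summands are generated in degrees $O(\lambda)$, and the torsion has exponent $O(\lambda/d)$. Thus $\theta$ is an isomorphism for $Y=\Omega^\infty D_j$.

By the five lemma $\theta$ is an isomorphism for $Y=P_k$. Its target is nonzero for a suitable $0\le i<d$, by (2.3.1) and (3.1.2). Hence $U(F\wedge\kappa)\neq0$.

Now suppose that $U$ vanishes on all free bounded modules. Put $M_0=F\wedge\kappa$. Let $M_{t+1}$ be the cofibre of a map from a free bounded module to $M_t$ which is onto in homotopy. The maps $M_t\to M_{t+1}$ are ghosts and induce monomorphisms on $U$. By (4.2.2) we get $U(M_0)=0$, a contradiction. ∎

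## Chapter 5. The lower bound

In this chapter we consider the elements of $\pi_*y$ which annihilate the unstable groups. We bound the height of the ideal which they generate, and deduce the theorems of the introduction.

### 5.1. The ideal of annihilators

Let $\Pi\subset R$ be the polynomial ring on the $b_{i,j}$ with $i+j+1\le2k-2$. The ring $R$ is a free $\Pi$-module.

Let $f\in\Pi$ be homogeneous of degree $e$, with $0<e\le\lambda$. By (1.2.1) we may regard $f$ as an element of $\pi_ey$. Right multiplication by $f$ induces homomorphisms
$$\pi_n(S^q;y^w)\to\pi_{n+e}(S^q;y^{w+e+1}),\qquad w\ge0,\quad 6(w+e)+20\le n\le\Lambda,\tag{5.1.1}$$
which depend additively on $f$. Let $\mathcal F$ be the finite set of those $f$ for which all these maps are zero. Let $I\subset\Pi$ be the ideal generated by $\mathcal F$.

**(5.1.2) Theorem.** *The ideal $I$ has height at most $k$ for all sufficiently large $p$.*

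*Proof.* Suppose that the height exceeds $k$ for infinitely many $p$. We use these primes to define $\mathbf S$.

Since $B$ is an $E_3$-ring, each $f\in\mathcal F$ acts as a natural endomorphism on $B$-modules. We define $N_0=B$ and cofibre sequences
$$N_t\xrightarrow{\ (f^{2^t})_f\ }\bigvee_{f\in\mathcal F}\Sigma^{-2^t|f|}N_t\longrightarrow N_{t+1},\qquad0\le t\le k,\tag{5.1.3}$$
with the evident shifts of weight. All these modules are narrow, so (1.3.1) applies to them.

*Step 1. The connecting maps $\Sigma^{-1}|N_{t+1}|\to|N_t|$ are ghosts.*

We show by induction that
$$\operatorname{Ext}^s_\Pi(\Pi/I,\pi_*N_t)=0\quad\text{for }s\le k-t .$$
For $t=0$ this holds since $R$ is free over $\Pi$ and $I$ has height greater than $k$.

Suppose it holds for some $t\le k$. Then $\pi_*N_t$ has no $I$-power torsion, so the first map in (5.1.3) is injective in homotopy. The resulting short exact sequence gives the assertion for $t+1$. Injectivity also shows that the connecting map is zero in homotopy. By (1.3.1)(c) its realization is a ghost.

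*Step 2. Let $\bigvee_aS^{n_a}$ be a wedge of finite type with $n_a\ge-O(\lambda)$, and choose an element $f_a\in\mathcal F$ for each summand. Then the map*
$$\bigvee_af_a^{2^t}:\ \bigvee_a\Sigma^{n_a}|N_t|\to\bigvee_a\Sigma^{n_a-2^t|f_a|}|N_t|$$
*induces zero on $U$.*

Let $t=0$. Each sufficiently high level of the ind-object is a direct sum of groups as on the left of (5.1.1). So the assertion holds by the definition of $\mathcal F$.

For the inductive step, the maps $f_a^{2^t}$ act on the wedge of the realized cofibre sequences (5.1.3). They are zero on $U$ of the two terms adjacent to $|N_{t+1}|$. By exactness their square is zero on $U$ of the remaining term.

*Step 3. Conclusion.*

Let $G\wedge y$ be a free bounded module. Smash the realization of (5.1.3) with $G$. Its first map is a diagonal followed by a map as in Step 2, so it is zero on $U$. Hence the connecting maps induce epimorphisms, and so does their composite
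$$U(G\wedge\Sigma^{-k-1}|N_{k+1}|)\to U(G\wedge y).$$
By Step 1 and (4.2.2) this composite is zero. Thus $U(G\wedge y)=0$ for every $G$, which contradicts (4.2.3). ∎

### 5.2. Proof of the theorems

*Proof of Theorem B.* Let $r$ be the largest rank of $\pi_i(S^q)_{(p)}$ for $i\le p^{2k}$.

For finitely generated $\mathbb Z_{(p)}$-modules, rank is subadditive in exact sequences and does not increase on subquotients. So, by the skeletal filtration, each group in (5.1.1) has rank at most $p^{2k^2}r$.

There are at most $\Lambda^2$ pairs $(w,n)$. Hence in each degree $0<e\le\lambda$ the elements of $\mathcal F$ form a subspace of $\Pi_e$ of codimension at most
$$\sigma=\Lambda^2p^{4k^2}r^2 .$$

By (5.1.2), $I$ is contained in a prime ideal of height at most $k$. After omitting at most $k$ of the variables of $\Pi$, the remaining ones are algebraically independent modulo this prime. The polynomial ring $\Pi'$ which they generate therefore meets $I$ trivially. It follows that $\dim\Pi'_e\le\sigma$ for $0<e\le\lambda$.

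We now count monomials. For $1\le a\le k-3$ there are $a$ variables $b_{i,j}$ with $i+j+1=k+1+a$, and each has degree less than $2p^{k+1+a}$. Give each of them an exponent less than $p^{k-3-a}$. The resulting monomials have degree at most $2k^2p^{2k-2}\le\lambda$. Their number is $p$ raised to the power
$$\sum_{a=1}^{k-3}a(k-3-a)=\binom{k-2}3\ \ge\ \frac{k^3}6-\frac{3k^2}2 .$$
Omitting $k$ variables lowers this exponent by at most $k^2$. Since $\lambda\Lambda^2=p^{6k-2}$, we obtain
$$p^{\,k^3/6-5k^2/2}\ \le\ 1+\lambda\sigma\ \le\ p^{\,4k^2+6k}\,r^2 .$$
Thus $\log_pr\ge k^3/12-13k^2/4-3k$. For $k\ge4$ this is at least $k^3/12-4k^2$. ∎

*Proof of Theorem A.* First let $N=q$ be odd. Choose $k$ with $k^2/24-2k>\max(C,0)$. For large $n$ there is a prime $p$ with $\frac12n^{1/2k}\le p\le n^{1/2k}$. Theorem B gives an $i\le n$ with
$$\operatorname{rank}\pi_i(S^q)\ \ge\ \bigl(\tfrac12n^{1/2k}\bigr)^{k^3/12-4k^2},$$
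and this exceeds $n^C$ for large $n$.

Now let $X$ be a simply connected finite complex with nonzero reduced rational homology. This includes the even spheres. If $\pi_*X\otimes\mathbb Q$ is infinite dimensional, then $\sum_{i\le n}\dim\pi_iX\otimes\mathbb Q$ grows exponentially [FHT], and we are done.

Otherwise $X$ has rational homotopy in some odd degree $q\ge3$, see [FHT]. By the theorem of McGibbon and Wilkerson [MW], for almost all $p$ the space $\Omega X$ is $p$-locally a product of odd spheres and of loop spaces of odd spheres. One of the factors is $\Omega S^q$. So $\pi_i(S^q)_{(p)}$ is a summand of $\pi_i(X)_{(p)}$ for all $i$ and almost all $p$, and the preceding argument applies. ∎
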